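\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand\E{\mathbb{E}}
\newcommand\Z{\mathbb{Z}}
\newcommand\R{\mathbb{R}}
\newcommand\Q{\mathbb{Q}}
\newcommand\A{\mathcal{A}}
\newcommand\cR{\mathcal{R}}
\newcommand\cL{\mathcal{L}}
\newcommand\cP{\mathcal{P}}
\newcommand\eps{\varepsilon}
\newcommand\vol{\operatorname{vol}}
\newcommand\GL{\operatorname{GL}}
\newcommand{\Mod}[1]{\;(\mathrm{mod}\,#1)}

\begin{document}
\title[Linear patterns of quadratic fields]{Linear patterns of quadratic fields with class number prime to three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $h(m)$ be the class number of $\Q(\sqrt m)$, and let $\psi_1,\dots,\psi_t$ be affine linear forms with pairwise non-proportional linear parts. On a convex body where $r$ of the forms are positive and the others negative, we show that
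$$3\nmid h(\psi_1(n))\cdots h(\psi_t(n))$$
holds for a proportion at least $(5/6)^r(1/2)^{t-r}$ of the lattice points. Thus the Davenport--Heilbronn lower bounds multiply, for any number of fields. For positive forms we also obtain the proportion $3^{-t}$ among the points at which all the forms are prime.

The main step shows that discriminants of binary cubic forms keep level of distribution $1/2$ when they are weighted by a nilsequence.

As an application, every large odd integer is a sum of three primes $p$ with $h(p)$ prime to $6$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

For a non-zero integer $m$, let $h(m)$ denote the class number of $\Q(\sqrt m)$. The parity of $h(m)$ is governed by genus theory; for example, $h(p)$ is odd for every prime $p$. Divisibility by $3$ has no such description and is studied through averages. Davenport and Heilbronn \cite{DH} proved that, over fundamental discriminants $D$ of a given sign,
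$$\lim_{X\to\infty}\E_{0<\pm D\leq X}\frac{|\mathrm{Cl}(D)[3]|-1}{2}=\theta_\pm,\qquad \theta_+=\frac16,\quad\theta_-=\frac12~.$$
Hence at least $5/6$ of the real and $1/2$ of the imaginary quadratic fields have class number prime to $3$. Nakagawa and Horie \cite{NH} extended this to arithmetic progressions, and Belabas and Fouvry \cite{BF} showed that $3\nmid h(p)$ for a positive proportion of the primes.

The problem of \emph{simultaneous indivisibility} asks for several related fields which all have class number prime to $3$. Byeon \cite{byeon} treated the pairs $\Q(\sqrt D),\Q(\sqrt{kD})$, see also Ito \cite{ito}, and Chattopadhyay and Saikia \cite{CS} treated real pairs $\Q(\sqrt D),\Q(\sqrt{D+k})$ with $4\mid k$. The survey \cite{KPM} has further references. The standard argument adds up the densities of the exceptional sets, so for $r$ real and $t-r$ imaginary fields it requires
\begin{equation}\label{union}
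\frac r6+\frac{t-r}{2}<1~.
\end{equation}
Even the densities $0.840\ldots$ and $0.560\ldots$ predicted by Cohen and Lenstra \cite{CL} would not take it to seven real or three imaginary fields. Szemer\'edi's theorem supplies larger patterns, but only translation-invariant ones, and in very small proportion.

In this paper we solve the problem for every linear pattern of finite complexity, with no restriction on the number of fields or on their signatures. For real fields we solve it in the primes as well.

\subsection*{Notation}
We write $[N]=\{1,\dots,N\}$, use $\E$ for averages, and let $\|x\|$ be the distance from $x$ to $\Z$. A system $\Psi=(\psi_1,\dots,\psi_t):\Z^d\to\Z^t$ of affine linear forms has \emph{finite complexity} if the linear parts of the $\psi_i$ are non-zero and pairwise non-proportional. These linear parts are fixed throughout. All estimates are uniform in the constant terms and in the convex body $K$.

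\subsection*{Methods}
Let $c(D)$ count the classes of irreducible binary cubic forms of discriminant $D$. For fundamental $D$ one has $1_{3\nmid h(D)}\geq 1-c(D)$. Inequalities of this kind cannot be multiplied together, because their right-hand sides change sign. Moreover, to evaluate correlations of $c$ by the method of Green and Tao \cite{GT-linear} one would need a pseudorandom majorant for $c$, and we do not have one.

The inequality does survive multiplication by a non-negative nilsequence. A lower bound for all such weighted averages is a lower bound, at almost every point, for the structured part of $1_{3\nmid h}$, and these pointwise bounds can be multiplied. This step is a variant of the transference principle of Bienvenu, Shao and Ter\"av\"ainen \cite{BiST}, whose Fourier-analytic predecessor is due to Matom\"aki and Shao \cite{MS}. No higher moment of $c$ enters.

It remains to bound averages of $c$ against nilsequences. We sum over the cubic forms themselves along lines. Each line gives a quartic subsequence of the nilsequence, which we analyse by adapting an argument of Matthiesen \cite[\S15]{M}. To sieve for primes we need the same estimate for discriminants divisible by $q$, on average over $q$ up to a level beyond $X^{1/3}$. We reach $X^{1/2-\eta}$. Without the nilsequence this level is known from Fourier-analytic methods \cite{TT,BTT}; our proof uses the self-duality of the lattices of forms with a double root modulo $q$.

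\subsection*{Results}

\begin{theorem}\label{main}
Let $\Psi:\Z^d\to\Z^t$ have finite complexity and let $0\leq r\leq t$. Suppose that $K\subset[-N,N]^d$ is a convex body with $\psi_i(K)\subset[1,N]$ for $i\leq r$ and $\psi_i(K)\subset[-N,-1]$ for $i>r$. Then
$$\big|\{n\in K\cap\Z^d:3\nmid h(\psi_1(n))\cdots h(\psi_t(n))\}\big|
\geq\Big(\frac56\Big)^r\Big(\frac12\Big)^{t-r}\vol(K)-o(N^d)~.$$
\end{theorem}

Applying the theorem to $n\mapsto\Psi(qn+a)$ gives the same proportion in every fixed residue class. Let $\cP$ be the set of primes $p$ with $\gcd(h(p),6)=1$.

\begin{theorem}\label{main-primes}
Let $\Psi:\Z^d\to\Z^t$ have finite complexity, and let $K\subset[-N,N]^d$ be a convex body with $\Psi(K)\subset[1,N]^t$. Then
$$\sum_{n\in K\cap\Z^d}\prod_{i=1}^t1_{\cP}(\psi_i(n))\log\psi_i(n)\geq3^{-t}\vol(K)\prod_p\beta_p-o(N^d)~,$$
where
$$\beta_p=\E_{a\in(\Z/p\Z)^d}\prod_{i=1}^t\frac{p}{p-1}1_{p\nmid\psi_i(a)}~.$$
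\end{theorem}

With all primes in place of $\cP$, the sum equals $\vol(K)\prod_p\beta_p+o(N^d)$ by the work of Green, Tao and Ziegler \cite{GT-linear,GT-mobius,GTZ}. Theorem \ref{main-primes} therefore retains a proportion $3^{-t}$ of the prime points.

Both theorems are lower bounds; we do not obtain the Cohen--Lenstra densities. Systems of infinite complexity, such as $n+1,\dots,n+t$, are not covered.

\begin{corollary}\label{cor}
\begin{enumerate}
\item Every sufficiently large odd integer is a sum of three primes from $\cP$.
\item For every $k\geq2$, the set $\cP$ contains infinitely many $k$-term progressions whose common difference is $p-1$ for some $p\in\cP$.
\item For every $k$, a positive proportion of the $x\in[N]^k$ satisfy $3\nmid h(-\sum_{i\in I}x_i)$ for all non-empty $I\subset[k]$.
\end{enumerate}
\end{corollary}

\begin{proof}[Proof of Corollary \ref{cor} from the theorems]
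For (1) take $\Psi=(n_1,n_2,N-n_1-n_2)$, for which $\prod_p\beta_p\gg1$ when $N$ is odd. For (2) take $n_2+1$ together with $n_1+jn_2$, $0\leq j<k$. All these forms equal $1$ at $(1,0)$, so every $\beta_p$ is positive, and $\beta_p=1+O(p^{-2})$. For (3) apply Theorem \ref{main} to the $2^k-1$ forms $-\sum_{i\in I}n_i$, with $kN$ in place of $N$.
\end{proof}

\section{A majorant via binary cubic forms}

We identify $f=a_0x^3+a_1x^2y+a_2xy^2+a_3y^3$ with its coefficient vector and put $|f|=\max|a_i|$. The discriminant is
\begin{equation}\label{disc}
\Delta(f)=a_1^2a_2^2-4a_0a_2^3-4a_1^3a_3-27a_0^2a_3^2+18a_0a_1a_2a_3~.
\end{equation}
The group $\GL_2$ acts by $(\gamma f)(x,y)=f((x,y)\gamma)/\det\gamma$, and $\Delta(\gamma f)=(\det\gamma)^2\Delta(f)$. Let $c(D)$ be the number of $\GL_2(\Z)$-classes of irreducible integral forms of discriminant $D$.

If $D$ is a fundamental discriminant and $3\mid h(D)$, then class field theory provides a cubic field of discriminant $D$. Its ring of integers corresponds to a class counted by $c(D)$; see \cite{DH,BhST}. Thus
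\begin{equation}\label{majorant}
1_{3\mid h(D)}\leq c(D)\qquad\text{for fundamental }D~.
\end{equation}

We use Davenport's reduction theory \cite{davenport}; see also \cite[\S5]{BhST}. For each sign there is a semi-algebraic cone $\cR^\pm\subset\{f\in\R^4:\pm\Delta(f)>0\}$ of reduced forms. It meets every class of irreducible integral forms with discriminant of that sign, and
\begin{equation}\label{volume}
\vol\{f\in\cR^\pm:|\Delta(f)|\leq X\}=\frac{\pi^2\theta_\pm}{12}X,\qquad\sum_{0<|D|\leq X}c(D)\ll X~.
\end{equation}
A reduced form has reduced Hessian if $\Delta>0$, and a reduced definite quadratic factor if $\Delta<0$. Hence every $f\in\cR^\pm$ can be written as
\begin{equation}\label{siegel}
f(x,y)=|\Delta(f)|^{1/4}f_0\big((x+\beta y)/z,\,zy\big),\qquad|\beta|\leq\tfrac12,\quad z\geq\tfrac12,
\end{equation}
with $|f_0|\ll1$. The next lemma allows us to discard forms with large coefficients.

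\begin{lemma}\label{cusp}
Let $X,Y\geq1$. All but $O(XY^{-2/3})$ classes of irreducible integral forms with $0<\pm\Delta\leq X$ contain some $f\in\cR^\pm$ with $|f|\leq YX^{1/4}$.
\end{lemma}

\begin{proof}
A reduced form $f$ in an exceptional class has $z\gg Y^{1/3}$ in \eqref{siegel}. Suppose that $z_0\leq z<2z_0$. The forms $f(x+jy,y)$ with $0\leq j\leq z^2$ are distinct, since $a_0\neq0$, and they lie in a box
$$a_i\ll X^{1/4}z_0^{2i-3}\qquad(0\leq i\leq3)~.$$
Again because $a_0\neq0$, all sides of this box are $\gg1$, so it contains $O(X)$ integral points. This range of $z$ therefore accounts for $O(X/z_0^2)$ classes. Now sum over dyadic $z_0$.
\end{proof}

\section{Distribution in residue classes}

Call $D\in\Z_p$ \emph{$p$-fundamental} if $p$ is odd and $p^2\nmid D$, or if $p=2$ and either $D\equiv1\Mod4$ or $D\equiv8,12\Mod{16}$. We need the fact that $\Delta$ has constant density on this set. Put $\rho_2=3/2$ and $\rho_p=1-p^{-2}$ for odd $p$, so that
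\begin{equation}\label{euler}
\prod_p\rho_p=12/\pi^2~.
\end{equation}

\begin{lemma}\label{local}
On the set of $p$-fundamental elements, the image under $\Delta$ of Haar measure on $\Z_p^4$ equals $\rho_p$ times Haar measure.
\end{lemma}

\begin{proof}
If $f$ is zero or has a triple root modulo $p$, we may assume that $p\mid a_1,a_2,a_3$. Then \eqref{disc} gives $p^2\mid\Delta(f)$, and $\Delta(f)\equiv0,4\Mod{16}$ if $p=2$. Such forms do not contribute.

Let $p$ be odd. The gradient of $\Delta$ is non-zero modulo $p$ at every remaining form: use Euler's identity if $p\nmid\Delta$, and $\partial\Delta/\partial a_3=-4$ at $x^2y$ otherwise. By Hensel's lemma it suffices to show that each residue is the discriminant of $p^3-p$ of the remaining forms modulo $p$. There are $p^3-p$ forms with a double and a simple root. The discriminant is a non-zero square precisely for the forms with three distinct rational roots and the irreducible forms, and these number
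$$(p-1)\Big(\binom{p+1}{3}+\frac{p^3-p}{3}\Big)=\frac{p-1}{2}(p^3-p)~.$$
Equally many forms have non-square discriminant. The action of $\GL_2$ spreads the values evenly over each square class.

Let $p=2$. Of the six forms modulo $2$ with odd discriminant, three are split or irreducible, and their lifts have $\Delta\equiv1\Mod8$. The lifts of the other three have $\Delta\equiv5\Mod8$. By invariance under squares of units, the density on either class is $8\cdot\frac3{16}=\frac32$. The six forms with a double and a simple root are equivalent to $x^2y$, so take $a_1$ odd, $a_0,a_2$ even and $a_3=2b$. As a polynomial in $b$, the discriminant is congruent to $a_1^2a_2^2+8b$ modulo $16$. It is thus uniformly distributed on $a_1^2a_2^2+8\Z_2$, and on $4\Z_2$ once $a_2$ varies. The resulting density is $4\cdot\frac6{16}=\frac32$.
\end{proof}

Define
$$\rho(D;Q)=Q^{-3}|\{f\bmod Q:\Delta(f)\equiv D\Mod Q\}|~,$$
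which is multiplicative in $Q$. The image measure in Lemma \ref{local} is within $O(p^{-2})$ of Haar measure in total variation. Therefore
\begin{equation}\label{rough}
\E_{D\bmod Q}|\rho(D;Q)-1|\ll1/w
\end{equation}
if all prime factors of $Q$ exceed $w$. For square-free $q$ let $\kappa(q)=\rho(0;q)/q$ be the density of forms with $q\mid\Delta$. For odd $p$ the lemma gives
\begin{equation}\label{kappa}
1-\kappa(p)=(1-p^{-1})(1-p^{-2})~.
\end{equation}

\section{A transference principle for lower bounds}

We use the terminology of \cite{GT-orbits,GT-regularity}. A \emph{nilsequence} of degree $\leq s$ and complexity $\leq M$ is a function $F(g(n)\Gamma)$. Here $g$ is a polynomial sequence on a filtered nilmanifold $G/\Gamma$ of degree $\leq s$, and $M$ bounds the dimension, the rationality of the Mal'cev basis and the Lipschitz norm of $F$. We call it a \emph{test sequence} if $F$ takes values in $[0,1]$.

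Let $\nu$ be a pseudorandom measure in the sense of \cite[\S6]{GT-linear}, of sufficiently high order in terms of $\Psi$, on a cyclic group whose prime order is a large constant multiple of $N$. The choice $\nu=1$ is allowed. We rely on four known results about real functions on $[N]$.

\begin{enumerate}
\item[(A)] \emph{Regularity} \cite[Thm.\,1.2]{GT-regularity}. Let $|\omega|\leq C$, let $\eps>0$, and let $\mathcal F$ be a growth function. For some $M=O_{s,C,\eps,\mathcal F}(1)$ one has $\omega=\omega^{\mathrm{nil}}+\omega^{\mathrm{sml}}+\omega^{\mathrm{unf}}$. Here $\omega^{\mathrm{nil}}$ is a nilsequence of degree $\leq s$ and complexity $\leq M$, $\E|\omega^{\mathrm{sml}}|^2\leq\eps^2$, and $\|\omega^{\mathrm{unf}}\|_{U^{s+1}[N]}\leq1/\mathcal F(M)$. Both $\omega^{\mathrm{nil}}$ and $\omega^{\mathrm{nil}}+\omega^{\mathrm{sml}}$ are bounded by $C$. (The virtual nilsequence of that theorem is a nilsequence on $G/\Gamma\times(\R/\Z)^2$.)
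\item[(B)] \emph{Nilsequences obstruct uniformity} \cite[Cor.\,11.6]{GT-linear}, with \cite[App.\,C]{GTZ} for polynomial sequences. If $\E|\omega|\leq C$ and $\|\omega\|_{U^{s+1}[N]}$ is small enough in terms of $s,C,M,\eps$, then $|\E\,\omega H|\leq\eps$ for all nilsequences $H$ of degree $\leq s$ and complexity $\leq M$.
\item[(C)] \emph{Dense model} \cite[Prop.\,10.3]{GT-linear}. If $|\omega|\leq C\nu$, there is $\tilde\omega$ with $|\tilde\omega|\leq C$ and $\|\omega-\tilde\omega\|_{U^{t+1}[N]}=o(1)$.
\item[(D)] \emph{Generalised von Neumann theorem} \cite[\S4 and Prop.\,7.1]{GT-linear}. Let $\Psi$ and $K$ be as in Theorem \ref{main-primes}. If $|\omega_i|\ll1+\nu$ for all $i$ and $\min_i\|\omega_i\|_{U^{t+1}[N]}\leq\eps$, then
$$\sum_{n\in K\cap\Z^d}\prod_i\omega_i(\psi_i(n))=(o_{\eps\to0}(1)+o(1))N^d~.$$
\end{enumerate}

The following variant of the principle in \cite{BiST} loses nothing in the constant.

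\begin{proposition}\label{transfer}
Let $\Psi$ and $K$ be as in Theorem \ref{main-primes}. Let $\delta_i\in[0,1]$ and $|\omega_i|\leq C\nu$ for $i\in[t]$. Suppose that, for each fixed $M$,
$$\E_{n\in[N]}\omega_i(n)H(n)\geq\delta_i\,\E_{n\in[N]}H(n)-o(1)$$
uniformly over test sequences $H$ of degree $\leq t$ and complexity $\leq M$. Then
$$\sum_{n\in K\cap\Z^d}\prod_{i=1}^t\omega_i(\psi_i(n))\geq\delta_1\cdots\delta_t\vol(K)-o(N^d)~.$$
\end{proposition}

\begin{proof}
Fix $\eps>0$. Apply (C) to $\omega_i$, and then (A) with $s=t$ to $\tilde\omega_i$. The function
$$H_i=\max(\delta_i-\omega_i^{\mathrm{nil}},0)/(C+1)$$
is a test sequence of complexity $\leq M+1$, where $M$ is the bound from (A). Choose $\mathcal F\geq1/\eps$ growing so fast that (B) gives $|\E\,\omega_i^{\mathrm{unf}}H_i|\leq\eps$. As $M$ is bounded independently of $N$, the hypothesis and (B) yield
$$(C+1)\E H_i^2=\E(\delta_i-\omega_i^{\mathrm{nil}})H_i\leq\E(\omega_i-\omega_i^{\mathrm{nil}})H_i+o(1)\leq2\eps+o(1)~.$$

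By (D) we may replace each $\omega_i$ in the sum by the bounded function $\omega_i^{\mathrm{nil}}+\omega_i^{\mathrm{sml}}$, at a cost of $(o_{\eps\to0}(1)+o(1))N^d$. This function is within $O(\eps^{1/2})+o(1)$ in $L^2[N]$ of
$$\omega_i^{\mathrm{nil}}+(C+1)H_i=\max(\omega_i^{\mathrm{nil}},\delta_i)~.$$
Each $\psi_i$ takes any given value $O(N^{d-1})$ times on $K\cap\Z^d$, so this second replacement costs $(O(\eps^{1/2})+o(1))N^d$. Every summand is now at least $\delta_1\cdots\delta_t$. Let $\eps\to0$.
\end{proof}

\section{$W$-trick and the reduction to a correlation estimate}

Let $w=w(N)\to\infty$. We call a progression $D(n)=\pm(Un+u)$ \emph{admissible} if $0\leq u\leq U\leq\log N$, if the primes dividing $U$ are exactly the $p\leq w$, and if $D(n)$ is $p$-fundamental for all $n$ and all $p\leq w$. Both theorems follow from the next estimate, whose proof occupies Sections \ref{lattices}--\ref{completion}.

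\begin{proposition}\label{correlation}
Fix $s$ and $M_1$. Uniformly over admissible progressions and over test sequences $H$ of degree $\leq s$ and complexity $\leq M_1$, we have
\begin{align}
\sum_{n\leq N}c(D(n))H(n)&\leq\theta_\pm\sum_{n\leq N}H(n)+o(N)~,\label{corr-all}\\
\frac{\phi(U)}{U}\log N\sideset{}{'}\sum_{n\leq N}c(D(n))H(n)&\leq4\theta_\pm\sum_{n\leq N}H(n)+o(N)~,\label{corr-prime}
\end{align}
where $\sum'$ is restricted to those $n$ for which the odd part of $|D(n)|$ is prime.
\end{proposition}

In both deductions we take $w=\log\log\log N$, choose a modulus $W$, and split $K\cap\Z^d$ into classes $Wm+a$ with $a\in[W]^d$. For positive forms write
$$\psi_i(Wm+a)=W\tilde\psi_i(m)+b_i,\qquad b_i\in[W]~.$$
The form $\tilde\psi_i$ has the same linear part as $\psi_i$, and $m$ ranges over a convex body of volume $\vol(K)/W^d$. Put $N_1=\lceil N/W\rceil+1$. After removing slabs of volume $O(N_1^{d-1})$ from this body, we are in the setting of Proposition \ref{transfer} at scale $N_1$. All error terms below are uniform in $a$.

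\begin{proof}[Proof of Theorem \ref{main} from Proposition \ref{correlation}]
Replace $\psi_i$ by $-\psi_i$ for $i>r$, keeping track of the sign. Let $\alpha=\lfloor w\rfloor$ and $W=\prod_{p\leq w}p^\alpha$, so that $W=(\log N)^{o(1)}$. Call $b\in[W]$ regular if $p^{\alpha-1}\nmid b$ for all $p\leq w$. The proportion of $a$ for which some $b_i$ is not regular is $O(\sum_pp^{1-\alpha})=o(1)$, and we discard these $a$.

For regular $b$ let $k^2$ be the largest square dividing $\gcd(b,W)$. The integer $\pm(Wn+b)/k^2$ is not divisible by $p^2$ for any $p\leq w$, and its residue modulo $4$ does not depend on $n$. Let $D(n)$ be this integer if the residue is $1$, and four times this integer otherwise. Then $D(n)$ is admissible. It is the discriminant of $\Q(\sqrt{\pm(Wn+b)})$ unless $p^2\mid D(n)$ for some $p>w$, which happens for $o(N_1)$ values of $n\leq N_1$.

By \eqref{majorant} and \eqref{corr-all}, the function $\omega(n)=1_{3\nmid h(\pm(Wn+b))}$ satisfies the hypothesis of Proposition \ref{transfer} with $\nu=1$ and $\delta=1-\theta_\pm$. Apply that proposition and sum over $a$.
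\end{proof}

\begin{proof}[Proof of Theorem \ref{main-primes} from Proposition \ref{correlation}]
Let $W=\prod_{p\leq w}p$. For $b\in[W]$ coprime to $W$ put
$$\Lambda_b(n)=\frac{\phi(W)}{W}\log(Wn+b)1_{Wn+b\text{ prime}},\qquad\omega_b(n)=\Lambda_b(n)1_{\cP}(Wn+b)~.$$
We have $\|\Lambda_b-1\|_{U^{t+1}[N_1]}=o(1)$ by \cite[Thm.\,7.2]{GT-linear} and \cite{GT-mobius,GTZ}. Hence (B) gives $\E\,\Lambda_bH=\E H+o(1)$ for test sequences of degree $\leq t$ and bounded complexity.

Once the parity of $n$ is fixed, $Wn+b$ is constant modulo $4$. For primes $p=Wn+b$, the discriminant $p$ or $4p$ of $\Q(\sqrt p)$ then lies in an admissible progression with $U=2W$ or $8W$. Since $h(p)$ is odd, \eqref{majorant} and \eqref{corr-prime}, applied to each parity, show that
$$\E\,\omega_bH\geq(1-4\theta_+)\E H-o(1)=\tfrac13\E H-o(1)~.$$
This is unaffected by setting $\omega_b(n)=0$ for $n<N_1^{3/5}$. After doing so, \cite[Prop.\,6.4]{GT-linear} provides a common pseudorandom majorant for $\omega_{b_1},\dots,\omega_{b_t}$.

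Proposition \ref{transfer} now applies, with $\delta_i=1/3$, whenever all $b_i$ are coprime to $W$. There are $W^d(\phi(W)/W)^t\prod_{p\leq w}\beta_p$ such $a$. Summing over them proves the theorem, because $\beta_p=1+O(p^{-2})$.
\end{proof}

\section{Lattices of forms with a double root}\label{lattices}

The aim of this section is to express the condition $q\mid\Delta(f)$ in terms of lattices, and to show that few of these lattices are skew.

For square-free $q$ and $\xi\in\mathbb P^1(\Z/q\Z)$, let $L(q,\xi)\subset\Z^4$ consist of the forms that vanish to order at least two at $\xi$ modulo each $p\mid q$. It has index $q^2$, and there are $\sigma(q)=\prod_{p\mid q}(p+1)$ choices of $\xi$. A non-zero form modulo $p$ of discriminant zero has exactly one multiple root. Therefore $1_{p\mid\Delta(f)}=\sum_\xi1_{f\in L(p,\xi)}-p1_{p\mid f}$, and for square-free $k$
\begin{equation}\label{expand}
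1_{k\mid\Delta(f)}=\sum_{eq=k}\mu(e)e\sum_\xi1_{f\in eL(q,\xi)},\qquad\kappa(k)=\sum_{eq=k}\mu(e)e\sum_\xi\frac1{e^4q^2}~.
\end{equation}
Let $\varpi(f)$ be the number of pairs $(q,\xi)$ with $f\in L(q,\xi)$.

\begin{lemma}\label{multiplicity}
For $V\geq1$ we have
$$\sum_{|f|\leq V,\ \Delta(f)\neq0}\varpi(f)^2\ll V^4(\log2V)^{O(1)}~.$$
\end{lemma}

\begin{proof}
The same bound with $\tau(|\Delta(f)|)$ in place of $\varpi(f)$ is standard. It follows from Landreau's inequality $\tau(n)^2\ll\sum_{m\mid n,\,m\leq n^{1/4}}\tau(m)^{O(1)}$ \cite{landreau}, since the forms with $p^j\mid\Delta$ have density $O(p^{-\max(1,j/4)})$. If $f=kf_1$ with $f_1$ primitive, then $\varpi(f)\leq k\tau(k)\tau(|\Delta(f_1)|)$. The lemma follows because $\sum_kk^2\tau(k)^2k^{-4}$ converges.
\end{proof}

Let $\lambda_1\leq\dots\leq\lambda_4$ be the successive minima of $L(q,\xi)$. We call $(q,\xi)$ \emph{$Z$-balanced} if $\lambda_1\geq q^{1/2}/Z$.

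\begin{lemma}\label{skew}
Let $Z\geq1$. If $(q,\xi)$ is $Z$-balanced, then $\lambda_4\ll Zq^{1/2}$. For $T\geq2$ and $1\leq R\leq T^2$, the pairs with $q\leq R$ that are not $Z$-balanced satisfy
$$\sum_{(q,\xi)}\Big(|\{f\in L(q,\xi):|f|\leq T\}|+\frac{T^4}{q^2}\Big)\ll\Big(T^2R+\frac{T^4}{Z}\Big)(\log T)^{O(1)}~.$$
\end{lemma}

\begin{proof}
The alternating form $\langle f,f'\rangle=3a_0a_3'-a_1a_2'+a_2a_1'-3a_3a_0'$ is $\mathrm{SL}_2$-invariant and has determinant $9$. Moving $\xi$ to $(1:0)$ shows that it is divisible by $q$ on $L=L(q,\xi)$. So $f\mapsto\langle f,\cdot\rangle/q$ maps $L$ onto a sublattice of index $9$ of its dual. Mahler's theorem on the minima of dual lattices gives
$$\lambda_1\lambda_4\asymp\lambda_2\lambda_3\asymp q~,$$
which proves the first claim. As $\lambda_1\ll q^{1/2}\leq T$, it also shows that the number of $f\in L$ with $|f|\leq T$ is
\begin{equation}\label{points}
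\ll\prod_{i=1}^4\Big(1+\frac T{\lambda_i}\Big)\ll\frac{T^2}{\lambda_1^2}+\frac{T^3}{\lambda_1q}+\frac{T^4}{q^2}\ll\frac{T^2}{\lambda_1^2}+\frac{T^4}{q^2}~.
\end{equation}

We count the pairs with $q\asymp R'$ and $\lambda_1\asymp\lambda$ by means of a shortest vector $v$. By Lemma \ref{multiplicity}, those with $\Delta(v)\neq0$ number $\ll\lambda^4(\log T)^{O(1)}$. If $\Delta(v)=0$, then $v=k\ell^2\ell'$ with primitive linear forms $\ell,\ell'$ and $k|\ell|^2\ll\lambda$. At each $p\mid q$ with $p\nmid k$, the point $\xi$ must be the root of $\ell$. The number of these pairs is thus
$$\ll\sum_{k\ll\lambda}\frac\lambda k\sum_{q\ll R'}\sigma(\gcd(k,q))\ll\lambda R'\sum_{k\ll\lambda}\frac{\tau(k)^2}{k}\ll\lambda R'(\log T)^{O(1)}~.$$
For $1\leq\lambda\ll\sqrt{R'}/Z$ we have
$$(\lambda^4+\lambda R')\Big(\frac{T^2}{\lambda^2}+\frac{T^4}{R'^2}\Big)\ll T^2R'+\frac{T^4}{Z}~.$$
In view of \eqref{points}, it remains to sum over dyadic $\lambda$ and $R'$.
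\end{proof}

\section{Equidistribution of subsequences along the discriminant}

Recall from \cite{GT-orbits} that $(g(n)\Gamma)_{n\leq N}$ is \emph{$\delta$-equidistributed} if the mean of every Lipschitz function $F$ along it is within $\delta\|F\|_{\mathrm{Lip}}$ of $\int F$. It is \emph{totally} $\delta$-equidistributed if this holds along each progression of length at least $\delta N$.

On a line with direction $v$, the discriminant is a quartic polynomial with leading coefficient $\Delta(v)$. We compare coefficients from the top downwards, as in Matthiesen's treatment of polynomial subsequences \cite[\S15]{M}. Our leading coefficients can be almost as large as $N$, so a single line carries too little information. We therefore also vary $v$, in the manner of the Type I estimate in \cite[\S3]{GT-mobius}.

\begin{proposition}\label{weyl}
Let $0<\delta<1/2$, and let $g$ be a polynomial sequence of degree $\leq s$ on a nilmanifold $G/\Gamma$ with a $\delta^{-1}$-rational Mal'cev basis. Let $C$ be large in terms of $s$ and $\dim G$. Suppose that $\delta^{-C}\leq N\leq T^4$ and $1\leq V\leq\delta^CT$, and let $k_0$ be an integer with $0<|k_0|\leq\delta^{-1}$.

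Assume that at least $\delta V^4$ integral forms $v$ with $|v|\leq V$ and $\Delta(v)\neq0$ have the following property. There is a polynomial $P_v(m)=\sum_{i\leq4}\gamma_im^i\in\Z[m]$ with
$$\gamma_4=k_0\Delta(v),\qquad|\gamma_i|\leq\delta^{-1}T^4(V/T)^i,$$
such that $(g(P_v(m))\Gamma)_{m\leq\ell}$ is not $\delta$-equidistributed for some $\ell\geq\delta T/V$.

Then $(g(n)\Gamma)_{n\leq N}$ is not totally $\delta^C$-equidistributed.
\end{proposition}

\begin{proof}
The sequence $g\circ P_v$ is polynomial for the filtration $(G_{\lceil i/4\rceil})_i$. The quantitative Leibman theorem \cite[Thm.\,2.9]{GT-orbits} gives a non-trivial horizontal character $\chi:G\to\R/\Z$ whose modulus, and the norm $\|\chi\circ g\circ P_v\|_{C^\infty[\ell]}$, are at most $\delta^{-O(1)}$. The same $\chi$ occurs for a set $\mathcal V$ of at least $\delta^{O(1)}V^4$ forms. Write $\chi(g(n))=\sum_{j\leq s}\alpha_jn^j$ with real $\alpha_j$. For $v\in\mathcal V$ and $i\geq1$, the coefficient $\beta_i$ of $m^i$ in $\sum_j\alpha_jP_v(m)^j$ then satisfies
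\begin{equation}\label{coefficients}
\|(4s)!\,\beta_i\|\leq\delta^{-O(1)}(V/T)^i~.
\end{equation}

We claim that there is a positive integer $k\leq\delta^{-O(1)}$ with
\begin{equation}\label{claim}
\|k\alpha_j\|\leq\delta^{-O(1)}T^{-4j}\qquad(1\leq j\leq s)~.
\end{equation}
Suppose that this has been arranged for all indices above $j$. We have
$$\beta_{4j}=\alpha_jk_0^j\Delta(v)^j+\sum_{l>j}\alpha_lC_l~,$$
with integers $|C_l|\leq\delta^{-O(1)}T^{4l}(V/T)^{4j}$. Put $k'=(4s)!\,k|k_0|^j$. By \eqref{coefficients} and the induction hypothesis,
$$\|k'\alpha_j\Delta(v)^j\|\leq\eps:=\delta^{-O(1)}(V/T)^{4j}\qquad(v\in\mathcal V)~.$$
If $V\leq\delta^{-O(1)}$, we may replace $k$ by $k'|\Delta(v)|^j$ for any one $v\in\mathcal V$.

Otherwise we use Vinogradov's lemma \cite[Lemma 4.5]{GT-orbits}, in the form of \cite[Lemma 2.3]{MSTT}. It concerns a real polynomial of degree $J$, with leading coefficient $\alpha$, which lies within $\eps$ of $\Z$ at $\delta'|I|$ or more integers of an interval $I$. Unless $\eps\gg\delta'$ or $|I|\ll\delta'^{-O(1)}$, there is a positive integer $k''\ll\delta'^{-O(1)}$ with $\|k''\alpha\|\ll\eps\delta'^{-O(1)}|I|^{-J}$.

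Let $v_0=x^2y+xy^2$, so that $\Delta(v_0)=1$. Some segment $\{v+mv_0:|m|\leq2V\}$ contains at least $\delta^{O(1)}V$ elements of $\mathcal V$. The polynomial $k'\alpha_j\Delta(v+mv_0)^j$ has degree $4j$ and leading coefficient $k'\alpha_j$, and $\eps\leq\delta^{C-O(1)}$. The lemma gives $k''\leq\delta^{-O(1)}$ with
$$\|k''k'\alpha_j\|\leq\delta^{-O(1)}\eps V^{-4j}\leq\delta^{-O(1)}T^{-4j}~.$$
Replacing $k$ by $k''k'$ completes the induction.

Since $N\leq T^4$, the bound \eqref{claim} shows that $k\chi(g(n))$ stays within $1/10$ of a constant for $n\leq\delta^{O(1)}N$. The function $\exp(2\pi ik\chi)$ has mean zero on $G/\Gamma$ and Lipschitz norm at most $\delta^{-O(1)}$, but its average over this range has modulus at least $1/2$. This proves the proposition.
\end{proof}

\section{The factorisation and the level of distribution}

Fix an admissible progression and a test sequence $H$ as in Proposition \ref{correlation}, and put
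$$X=U(N+1),\qquad\cL=\log X,\qquad T=X^{1/4}\cL^6~.$$
Implied constants may depend on $s$ and $M_1$, and on the parameters $B$ and $\eta$ below. Exponents written $O(1)$ do not depend on $B$.

\begin{lemma}\label{cells}
For every $B>0$ there are $M$ with $\cL^{30}\leq M\ll\cL^{O_B(1)}$, an integer $Q_0\leq M$, and a partition of $[N]$ into $O(M^3)$ progressions $P$ of difference $Q_0$ and length $\gg N/M^3$, such that
$$H(n)=H_P(n)+O(1/M)\quad(n\in P),\qquad H_P(n)=F_P(g_P(n)\Gamma_P)~.$$
Here $G_P/\Gamma_P$ has dimension $\leq M_1$, degree $\leq s$ and an $M^{O(1)}$-rational Mal'cev basis. The function $F_P$ takes values in $[0,1]$ and has Lipschitz norm at most $M^{O(1)}$, and $(g_P(n)\Gamma_P)_{n\leq N}$ is totally $M^{-B}$-equidistributed.
\end{lemma}

\begin{proof}
This is the reduction in \cite[\S2]{GT-mobius}. Write $H(n)=F(g(n)\Gamma)$. Apply the factorisation theorem \cite[Thm.\,1.19]{GT-orbits} with initial parameter $\cL^{30}$ and an exponent that is large in terms of $B$. It gives $g=\eps g'\gamma$, where $\eps$ is $(M,N)$-smooth, $g'$ is totally equidistributed on a subnilmanifold, and $\gamma(n)\Gamma$ has period $Q_0\leq M$. Intersect the classes modulo $Q_0$ with intervals of length $\asymp N/M^2$. On each resulting $P$ we have $\gamma(n)\Gamma=\gamma_P\Gamma$, while $\eps(n)$ is within $O(1/M)$ of a fixed $\eps_P$. Take $g_P=\gamma_P^{-1}g'\gamma_P$ and $F_P(x)=F(\eps_P\gamma_Px)$. The stated bounds are those of the Claim in \cite[\S2]{GT-mobius}.
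\end{proof}

Put $Q=UQ_0$ and $m_P=\int F_P$. For large $B$, total equidistribution gives
\begin{equation}\label{mean}
m_P|P|=\sum_{n\in P}\big(H(n)+O(1/M)\big)~.
\end{equation}
The numbers $D(n)$ with $n\in P$ are the members of a class $D_P\bmod Q$ in an interval $I_P$ of length at most $Q|P|$. Define
\begin{align*}
\cR_P&=\{f\in\cR^\pm:|f|\leq T,\ \Delta(f)\in I_P\}~,\\
\A_P&=\{f\in\cR_P\cap\Z^4:\Delta(f)\equiv D_P\Mod Q\}~,
\end{align*}
and $n(f)=(\pm\Delta(f)-u)/U$. By \eqref{volume}, the expected size of $\A_P$ satisfies
\begin{equation}\label{expected}
X_P:=\frac{\rho(D_P;Q)}{Q}\vol(\cR_P)\leq\frac{\pi^2\theta_\pm}{12}\rho(D_P;Q)|P|~.
\end{equation}
We also have $X_P\ll T^4$ trivially.

\begin{proposition}[Level of distribution]\label{level}
Fix $0<\eta<1/4$. If $B$ is large enough, then for every $P$
$$\sum_{\substack{k\leq X^{1/2-\eta}\\ \gcd(k,Q)=1}}\mu^2(k)\bigg|\sum_{\substack{f\in\A_P\\k\mid\Delta(f)}}H_P(n(f))-\kappa(k)m_PX_P\bigg|\ll\frac X{M^5}~.$$
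\end{proposition}

\begin{proof}
Let $Z=M^A$ for a large absolute constant $A$. It suffices to prove the bound $T^4\cL^{O(1)}/Z$ with an absolute exponent of $\cL$. By \eqref{expand} the sum is at most
\begin{equation}\label{three}
\sum_{e,q,\xi}e\,\bigg|\sum_{f\in\A_P\cap eL(q,\xi)}H_P(n(f))-\frac{m_PX_P}{e^4q^2}\bigg|~,
\end{equation}
where $eq\leq X^{1/2-\eta}$ is square-free and coprime to $Q$.

\emph{Large $e$ and skew lattices.} By Lemma \ref{multiplicity}, the terms with $e>Z$ contribute
$$\ll\sum_{e>Z}e\sum_{\substack{|f|\leq T/e\\\Delta(f)\neq0}}\varpi(f)+T^4\sum_{e>Z}e^{-3}\sum_{q\leq X}\frac{\sigma(q)}{q^2}\ll\frac{T^4\cL^{O(1)}}{Z^2}~.$$
By Lemma \ref{skew}, the terms with $e\leq Z$ for which $(q,\xi)$ is not $Z^3$-balanced contribute
$$\ll Z^2\big(T^2X^{1/2-\eta}+T^4Z^{-3}\big)\cL^{O(1)}\ll T^4\cL^{O(1)}/Z~.$$
From now on $e\leq Z$ and $(q,\xi)$ is $Z^3$-balanced. Write $L=L(q,\xi)$. The lattice $QeL$ has a basis of vectors of length $\ll QZ^4q^{1/2}\ll TX^{-\eta/3}$.

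\emph{The main term.} Since $eL$ surjects onto $(\Z/Q\Z)^4$, the congruence $\Delta(f)\equiv D_P\Mod Q$ selects $Q^3\rho(D_P;Q)$ cosets of $QeL$ in $eL$. The boundary of $\cR_P$ lies in $O(1)$ hypersurfaces of bounded degree, so its $y$-neighbourhood has volume $O(T^3y)$ for $y\leq T$. Counting fundamental cells gives
$$|\A_P\cap eL|=\frac{X_P+O(T^4X^{-\eta/3})}{e^4q^2}~.$$
These errors contribute $O(T^4X^{-\eta/3}\cL)$ to \eqref{three}. It remains to show that
\begin{equation}\label{minor}
\sum_{e,q,\xi}e\,|S(e,q,\xi)|\leq\frac{T^4}{Z},\qquad S(e,q,\xi)=\sum_{f\in\A_P\cap eL}\big(H_P(n(f))-m_P\big)~.
\end{equation}

\emph{The oscillating term.} Suppose that \eqref{minor} fails. We write $a\gtrsim b$ for $a\geq M^{-O(1)}b$. There are $e$ and $R\leq X^{1/2-\eta}$ such that the terms with this $e$ and with $R\leq q<2R$ have $\sum|S|\gtrsim T^4$. These terms number $O(R^2)$, and each is $O(T^4/R^2)$. Hence $|S|\gtrsim T^4/R^2$ for $\gtrsim R^2$ pairs $(q,\xi)$.

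Each of the corresponding lattices $L$ contains four independent vectors of length $\ll Z^3R^{1/2}$. The quartic $\Delta$ cannot vanish at all their combinations with coefficients in $\{0,\dots,4\}$. So we may choose $v\in L$ with $\Delta(v)\neq0$ and $|v|\leq V$, where $V\asymp Z^3R^{1/2}$. The set $\mathcal V$ of chosen forms has $\sum_{v\in\mathcal V}\varpi(v)\gtrsim R^2$. By the Cauchy--Schwarz inequality and Lemma \ref{multiplicity}, $|\mathcal V|\gtrsim V^4$.

Fix one of these lattices and its vector $v$, and put $v'=Qev$. Every line $f+\Z v'\subset eL$ that meets $[-T,T]^4$ has $\gtrsim T/V$ points in $[-2T,2T]^4$. Hence there are $\lesssim(T^4/R^2)(V/T)$ such lines. On each of them $\Delta$ is constant modulo $Q$, so $\A_P$ cuts out $O(1)$ segments. One segment $\{f+mv':1\leq m\leq\ell\}$ must therefore satisfy
$$\Big|\sum_{m\leq\ell}\big(H_P(n(f+mv'))-m_P\big)\Big|\gtrsim T/V~.$$
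This forces $\ell\gtrsim T/V$. We also have $\ell\lesssim T/V$, because $|v|\geq\lambda_1\gtrsim V$.

Put $P_v(m)=n(f+mv')$. As $U\mid Q$, this polynomial has integer coefficients $\gamma_i$. They satisfy $|\gamma_i|\lesssim T^{4-i}V^i$ and $\gamma_4=\pm(Qe)^4\Delta(v)/U$. Moreover $T/V\gg X^{\eta/3}$ exceeds any fixed power of $M$. All hypotheses of Proposition \ref{weyl} thus hold for $g_P$ with $\delta=M^{-O(1)}$. For large $B$, its conclusion contradicts Lemma \ref{cells}.
\end{proof}

\section{Completion of the correlation estimate}\label{completion}

We now prove Proposition \ref{correlation}. Fix a small $\eta>0$, and choose $B$ so that \eqref{mean} and Proposition \ref{level} hold. Lemma \ref{cusp} with $Y=\cL^6$ and Lemma \ref{cells} show that, for any $\mathcal S\subset[N]$,
\begin{equation}\label{start}
\sum_{n\in\mathcal S}c(D(n))H(n)\leq\sum_P\sum_{\substack{f\in\A_P\\n(f)\in\mathcal S}}H_P(n(f))+O\Big(\frac X{\cL^4}+\frac{T^4}{M}\Big)~.
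\end{equation}
This error is $o(N/\log N)$. So is the error in Proposition \ref{level}, summed over all $P$.

Let $Q'\leq M$ be the largest divisor of $Q$ with no prime factor $\leq w$. By admissibility and Lemma \ref{local},
$$\rho(D(n);Q)=\rho(D(n);Q')\prod_{p\leq w}\rho_p~.$$
Together with \eqref{euler}, \eqref{mean} and \eqref{expected}, this gives
\begin{equation}\label{cell-main}
m_PX_P\leq(\theta_\pm+o(1))\sum_{n\in P}\rho(D(n);Q')\big(H(n)+O(1/M)\big)~.
\end{equation}

\subsection*{Proof of \eqref{corr-all}}
Take $\mathcal S=[N]$ in \eqref{start}, and apply the term $k=1$ of Proposition \ref{level} followed by \eqref{cell-main}. Since $U$ is coprime to $Q'$, the bound \eqref{rough} gives
$$\sum_{n\leq N}|\rho(D(n);Q')-1|\ll N/w~,$$
and \eqref{corr-all} follows.

\subsection*{Proof of \eqref{corr-prime}}
Put $z=X^{1/4-\eta/2}$. By \eqref{volume}, the $n$ for which the odd part of $|D(n)|$ is at most $z$ contribute $O(z)$ to $\sum'$. Let $\mathcal S$ consist of the $n$ for which it is a prime exceeding $z$. For these $n$, the integer $D(n)$ is coprime to $Q'$ and has no prime factor $p<z$ with $p\nmid Q$.

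For each $P$ with $\gcd(D_P,Q')=1$, we sift the numbers $\Delta(f)$, $f\in\A_P$, with the non-negative weights $H_P(n(f))$. Proposition \ref{level} controls the remainders up to level $z^2$. The upper bound of the linear sieve \cite[Ch.\,12]{FI} at this level shows that the sifted sum is at most
$$(\exp(\gamma_0)+o(1))\,m_PX_P\prod_{p<z,\ p\nmid Q}(1-\kappa(p))+O(X/M^5)~,$$
where $\gamma_0$ is Euler's constant. By \eqref{kappa} and Mertens' theorem, the main term is at most
$$(1+o(1))\frac{Q}{\phi(Q)}\frac{m_PX_P}{\log z}~.$$
We have $Q/\phi(Q)=(U/\phi(U))(Q'/\phi(Q'))$ and $\log N/\log z\leq4/(1-2\eta)$. Also $\rho(D_P;Q')\leq1$ for these $P$, by Lemma \ref{local}. Hence \eqref{start} and \eqref{cell-main} bound the left-hand side of \eqref{corr-prime} by
\begin{equation}\label{last}
\frac{4\theta_\pm}{1-2\eta}\sum_{n\leq N}\Theta(n)H(n)+o(N),\qquad\Theta(n)=\frac{Q'}{\phi(Q')}1_{\gcd(D(n),Q')=1}~.
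\end{equation}

It remains to remove $\Theta$. Any two of the forms $n+\iota\cdot m$ with $\iota\in\{0,1\}^{s+1}$ are linearly independent modulo every prime. For any set of vertices $\iota$, the mean of $\prod_\iota\Theta(n+\iota\cdot m)$ over $n$ and $m$ modulo $Q'$ is therefore
$$\prod_{p\mid Q'}\big(1+O(p^{-2})\big)=1+O(1/w)~.$$
As $Q'=N^{o(1)}$, expanding the Gowers norm gives $\|\Theta-1\|_{U^{s+1}[N]}=o(1)$. By (B) we may replace $\Theta$ by $1$ in \eqref{last}. Letting $\eta\to0$ proves \eqref{corr-prime}. This establishes Proposition \ref{correlation}, and with it Theorems \ref{main} and \ref{main-primes}.\qed

\end{document}
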